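\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate,fullpage,hyperref}

\newtheorem{thm}{Theorem}
\renewcommand{\thethm}{\Alph{thm}}
\newtheorem*{thm*}{Theorem}
\newtheorem*{cor}{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{recollection}[theorem]{Recollection}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\K}{\mathrm{K}}
\newcommand{\TC}{\mathrm{TC}}
\newcommand{\THH}{\mathrm{THH}}
\newcommand{\MU}{\mathrm{MU}}
\newcommand{\BP}{\mathrm{BP}}
\newcommand{\Sp}{\mathsf{Sp}}
\newcommand{\CycSp}{\mathsf{CycSp}}
\newcommand{\Perf}{\mathsf{Perf}}
\newcommand{\Tot}{\mathrm{Tot}}
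\newcommand{\map}{\mathrm{map}}
\newcommand{\fib}{\mathrm{fib}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}

\begin{document}

\title{Purity and descent for $K(n)$-local algebraic $K$-theory}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The $K(n)$-local algebraic $K$-theory of a ring spectrum depends only on the $K(n-1)\oplus K(n)$-localization of the ring. This answers a question of Land, Mathew, Meier and Tamme. The proof rests on a nilpotent form of descent along $\bS\to\MU$.
\end{abstract}

\tableofcontents

\section{Introduction}

This paper is about the following statement.

\begin{thm*}
Fix a prime $p$ and a height $n\ge 2$. For every $\bE_1$-ring $A$, the map
\[
\K(A)\longrightarrow \K\big(L_{K(n-1)\oplus K(n)}A\big)
\]
is a $K(n)$-local equivalence.
\end{thm*}

With telescopes in place of Morava $K$-theories, this is the purity theorem of \cite{LMMT,CMNN}. The two kinds of localization differ at every height above one. Even so, it follows from the theorem that no $K(m)$ with $m\ge1$ distinguishes $\K(L_n^f\bS)$ from $\K(L_n\bS)$.

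\subsection*{The Purity Question}

Waldhausen \cite{Wal} proposed to study the $K$-theory of the $p$-local sphere one chromatic height at a time, by means of the tower
\[
\K(\bS_{(p)})\to\cdots\to\K(L_2\bS)\to\K(L_1\bS)\to\K(\mathbb{Q}).
\]
There is a second tower, built from the finite localizations $L_n^f$. It is more accessible, because the kernel of $L_n^f$ is generated by finite spectra and so gives a localization sequence in $K$-theory. The theory that has grown from this proposal is accordingly telescopic. Its central result, due to Land, Mathew, Meier and Tamme \cite{LMMT} and to Clausen, Mathew, Naumann and Noel \cite{CMNN}, says that
\[
L_{T(n)}\K(A)\simeq L_{T(n)}\K\big(L_{T(n-1)\oplus T(n)}A\big).
\]
The localizations that can be computed, on the other hand, are those at the Morava $K$-theories. The authors of \cite{LMMT} asked whether their theorem remains true when each $T(i)$ is replaced by $K(i)$.

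The answer is yes whenever the telescopic and Morava localizations of $A$ agree, for example when $n=1$ or when $A$ is an $\MU$-algebra. It is also yes when $L_{K(n-1)\oplus K(n)}A=0$, since a $K(i)$-acyclic ring is $T(i)$-acyclic by the nilpotence theorem. This last argument needs a unit, so it does not apply to the fiber of a ring map. The general case would follow from the telescope conjecture, which Burklund, Hahn, Levy and Schlank disproved at all heights $n\ge2$ \cite{BHLS}.

One would like to reduce to the case of $\MU$-algebras. For connective $A$, Dundas and Rognes \cite{DR} proved that
\[
\K(A)\simeq\Tot\,\K(A\otimes\MU^{\otimes\bullet+1}).
\]
This totalization converges because the error terms become highly connected, and connectivity gives no control after $K(n)$-localization. What is needed is a horizontal vanishing line. We produce one that is uniform in $A$.

\subsection*{Main Results}

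Our first theorem is a purity statement with coefficients in an arbitrary commutative ring spectrum.

\begin{thm}[Relative Purity]\label{thm:purity}
Let $n\ge2$, let $B$ be an $\bE_\infty$-ring, and let $f\colon A\to A'$ be a map of $\bE_1$-rings. If $f$ is a $B\otimes(T(n-1)\oplus T(n))$-equivalence, then $\K(f)$ is a $B\otimes T(n)$-equivalence.
\end{thm}

The case $B=\bS$ is telescopic purity, which is an input to the proof. The case $B=\MU$ is the theorem stated at the outset.

\begin{cor}
(Corollaries \ref{cor:morava} and \ref{cor:towers}.) For $n\ge2$, algebraic $K$-theory carries $K(n-1)\oplus K(n)$-equivalences of $\bE_1$-rings to $K(n)$-equivalences. In particular, for every $\bE_1$-ring $A$ and every $n\ge1$:
\begin{enumerate}[{\rm (i)}]
\item $\K(L_n^fA)\to\K(L_nA)$ is a $K(m)$-equivalence for all $m\ge1$;
\item $\K(L_{T(n)}A)\to\K(L_{K(n)}A)$ is a $K(n+1)$-equivalence.
\end{enumerate}
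\end{cor}

The second theorem supplies the vanishing line. It requires no connectivity or finiteness hypothesis.

\begin{thm}[Descent]\label{thm:descent}
Let $n\ge2$ and let $B$ be any $\bE_\infty$-ring with $K(n)_*B\neq0$. For every small stable category $\cC$, the map
\[
L_{K(n)}\K(\cC)\longrightarrow\Tot\,L_{K(n)}\K(\cC\otimes B^{\otimes\bullet+1})
\]
is an equivalence. The descent spectral sequence
\[
E_2^{s,t}=\pi^s\,K(n)_t\,\K(\cC\otimes B^{\otimes\bullet+1})\Longrightarrow K(n)_{t-s}\K(\cC)
\]
has $E_3^{s,t}=0$ for all $s\ge2$.
\end{thm}

Waldhausen conjectured that his tower converges to $\K(\bS_{(p)})$. Blumberg, Mandell and Yuan \cite{BMY} used telescopic purity to show that $\K(\bS_{(p)})_{(p)}$ is a summand of the limit of the $L_n^f$-tower. Theorem \ref{thm:purity} lets us run their argument for the $L_n$-tower. We do so only after $p$-completion and in large degrees.

\begin{thm}[Splitting]\label{thm:split}
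There is an integer $d$ for which
\[
\tau_{\ge d}\big(\K(\bS_{(p)})^\wedge_p\big)\longrightarrow\tau_{\ge d}\big(\lim_n\K(L_n\bS)^\wedge_p\big)
\]
is the inclusion of a direct summand.
\end{thm}

All three results come from one fact about cyclotomic spectra.

\begin{thm}[Nilpotence]\label{thm:nil}
Let $B$ be a connective $\bE_\infty$-ring, and let $I$ be the fiber of the unit $\bS\to\THH(B)$ in cyclotomic spectra. For every bounded below cyclotomic spectrum $X$, the map
\[
B\otimes\TC(X\otimes I\otimes I)/p\longrightarrow B\otimes\TC(X)/p
\]
is nullhomotopic.
\end{thm}

The strategy for Theorem \ref{thm:nil} has a parallel in the work of Hahn and Wilson on $\K(\BP\langle n\rangle)$ \cite{HW}. They control $\TC$ by treating the circle action and the Frobenius as two separate problems. They handle the circle action by passing to Hochschild homology relative to $\MU$, and they return to absolute Hochschild homology along a horizontal vanishing line \cite[Proposition 6.1.1]{HW}. Their vanishing line comes from a calculation particular to $\BP\langle n\rangle$.

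We apply a similar separation to the covering $\bS\to B$ itself. The map to relative Hochschild homology, $\THH(B)\to\THH(B/B)=B$, splits this covering equivariantly once we take coefficients in $B$. The splitting need not commute with the Frobenius, but correcting for this costs only one more factor of $I$. Finally, a theorem of Clausen, Mathew and Morrow \cite{CMM} moves the coefficients outside of $\TC$. Nothing about $X$ has to be computed, which is why the result is uniform.

\subsection*{Remarks on the Hypotheses}

\begin{remark}
Neither height can be dropped from the purity statement, and its conclusion cannot be strengthened to a $T(n)$-equivalence. See Examples \ref{ex:heights} and \ref{ex:telescopic}. In particular, one cannot obtain it by localizing a stronger telescopic statement.
\end{remark}

\begin{remark}
Theorem \ref{thm:descent} fails if $B$ is only an $\bE_m$-ring, however large $m$ is (Example \ref{ex:Em}).
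\end{remark}

\begin{remark}
Descent for localized $K$-theory along Galois extensions by finite $p$-groups is proved in \cite{CMNN}. It is extended to $\pi$-finite $p$-groups, and $K(n+1)$-locally to the cyclotomic tower, in \cite{BCSY}. Those theorems concern covers of rings of height $n$, and their effect on $K$-theory at height $n+1$. Theorem \ref{thm:descent} concerns covers of the sphere which are nontrivial at the height where $K$-theory is localized.
\end{remark}

\subsection*{Open Questions}

Example \ref{ex:telescopic} shows that $T(n)$-local $K$-theory detects the failure of the telescope conjecture at height $n$. We do not know whether it detects the failure one height lower.

\begin{question}
For $n\ge2$, is $\K(L_{T(n)}\bS)\to\K(L_{K(n)}\bS)$ a $T(n+1)$-equivalence?
\end{question}

We reach nonconnective rings only through their connective covers. This discards rational information, and it is one reason that Theorem \ref{thm:split} does not prove Waldhausen's conjecture.

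\begin{question}
Is $\K(L_n^f\bS)\to\K(L_n\bS)$ a rational equivalence?
\end{question}

\subsubsection*{Conventions and notation}
\begin{itemize}
\item Categories are $\infty$-categories \cite{HA}, and small stable categories are idempotent complete. A \textbf{ring} is an $\bE_1$-ring spectrum, and $\K$ is nonconnective algebraic $K$-theory. For a small stable category $\cC$ and a ring $B$, we write $\cC\otimes B$ for $\cC\otimes\Perf(B)$.
\item The prime $p$ is fixed. For $n\ge1$, $T(n)$ is the telescope of a $v_n$-self map of a finite $p$-local spectrum of type $n$. We set $T(0)=K(0)=\mathbb{Q}$. The functors $L_n^f$ and $L_n$ are the localizations at $T(0)\oplus\cdots\oplus T(n)$ and $K(0)\oplus\cdots\oplus K(n)$.
\item A map is an \textbf{$E$-equivalence} if it becomes an equivalence after tensoring with $E$. Every $T(n)$-equivalence is a $K(n)$-equivalence. For $n\ge1$, bounded above spectra are $T(n)$-acyclic, and $T(n)/p$ has the same acyclics as $T(n)$.
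\item We write $\Sp^{BS^1}$ for the category of spectra with an action of the circle.
\end{itemize}

\section{The Nilpotence Theorem}\label{sec:nil}

Throughout this section $B$ is a connective $\bE_\infty$-ring, and
\[
\iota\colon I\longrightarrow\bS
\]
is the fiber of the unit of $\THH(B)$, formed in cyclotomic spectra. Note that $I$ is $(-1)$-connective.

\subsection{Outline of the Proof}

We first bring the coefficients $B$ inside $\TC$, so that we may work with maps of cyclotomic spectra (\S\ref{ssec:background}). We then show that $B\otimes\iota$ is null as a map of spectra with circle action (\S\ref{ssec:circle}), and that any composite of two maps with this property is null as a map of cyclotomic spectra (\S\ref{ssec:frobenius}). These steps are combined in \S\ref{ssec:proofnil}.

\subsection{Background: Cyclotomic Spectra}\label{ssec:background}

\begin{recollection}\label{rec:cyc}
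A cyclotomic spectrum is an object $X\in\Sp^{BS^1}$ with an equivariant map $\varphi_\ell\colon X\to X^{tC_\ell}$ for each prime $\ell$. We use the following facts from \cite[\S II.1, \S IV.2]{NS}.
\begin{enumerate}[(a)]
\item Cyclotomic spectra form a stable, presentably symmetric monoidal category $\CycSp$. The forgetful functor $U\colon\CycSp\to\Sp^{BS^1}$ is symmetric monoidal and preserves colimits. In particular one can tensor a cyclotomic spectrum $X$ with a spectrum $E$, and $U(E\otimes X)=E\otimes UX$ with trivial action on $E$.
\item There is a fiber sequence, natural in $X$ and $Y$,
\[
\map_{\CycSp}(X,Y)\longrightarrow\map_{\Sp^{BS^1}}(UX,UY)\longrightarrow\prod_\ell\map_{\Sp^{BS^1}}\big(UX,(UY)^{tC_\ell}\big).
\]
By definition, $\TC(Y)=\map_{\CycSp}(\bS,Y)$.
\item $\THH$ is a symmetric monoidal functor from rings to $\CycSp$. For a connective ring $A$ we write $\TC(A)=\TC(\THH(A))$.
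\item For an $\bE_\infty$-ring $B$, the object $U\THH(B)$ is initial among $\bE_\infty$-rings with circle action that receive a nonequivariant $\bE_\infty$-map from $B$.
\end{enumerate}
\end{recollection}

\begin{theorem}[Clausen--Mathew--Morrow {\cite[\S2]{CMM}}]\label{thm:cmm}
The functor $\TC(-)/p$, from connective cyclotomic spectra to spectra, preserves all colimits.
\end{theorem}

\begin{corollary}\label{cor:assembly}
If $E$ is a connective spectrum and $Y$ is a bounded below cyclotomic spectrum, then the natural assembly map
\[
E\otimes\TC(Y)/p\longrightarrow\TC(E\otimes Y)/p
\]
is an equivalence.
\end{corollary}

\begin{proof}
After suspending we may assume that $Y$ is connective. By Theorem \ref{thm:cmm}, both sides then preserve colimits in the connective spectrum $E$. The map is an equivalence for $E=\bS$, and $\bS$ generates the connective spectra under colimits.
\end{proof}

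\subsection{The circle action}\label{ssec:circle}

\begin{lemma}\label{lem:circle}
The map $U(B\otimes\iota)\colon U(B\otimes I)\to U(B\otimes\bS)$ is null in $\Sp^{BS^1}$.
\end{lemma}

\begin{proof}
Give $B$ the trivial action. By Recollection \ref{rec:cyc}(d), the identity of $B$ extends to an equivariant map of $\bE_\infty$-rings
\[
\varepsilon\colon U\THH(B)\longrightarrow B.
\]
This is the map from $\THH(B)$ to $\THH(B/B)$. Because $\varepsilon$ preserves units, the composite
\[
B\otimes\bS\longrightarrow B\otimes U\THH(B)\xrightarrow{\ 1\otimes\varepsilon\ }B\otimes B\longrightarrow B
\]
is equivariantly homotopic to the identity. So the first arrow has a retraction in $\Sp^{BS^1}$. The map from its fiber, which is $U(B\otimes\iota)$, is therefore null.
\end{proof}

\subsection{The Frobenius}\label{ssec:frobenius}

The next lemma is a formal property of the Nikolaus--Scholze description of $\CycSp$, and we do not claim it as new.

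\begin{lemma}\label{lem:square}
Let $f\colon X\to Y$ and $g\colon Y\to Z$ be maps of cyclotomic spectra. If $Uf$ and $Ug$ are both null in $\Sp^{BS^1}$, then $g\circ f$ is null in $\CycSp$.
\end{lemma}

\begin{proof}
Put $P(Y)=\prod_\ell\map_{\Sp^{BS^1}}(UX,(UY)^{tC_\ell})$. Recollection \ref{rec:cyc}(b) gives an exact sequence, natural in $Y$,
\[
\pi_1P(Y)\xrightarrow{\ \partial\ }\pi_0\map_{\CycSp}(X,Y)\longrightarrow\pi_0\map_{\Sp^{BS^1}}(UX,UY).
\]
Since $Uf$ is null, $f=\partial\alpha$ for some $\alpha\in\pi_1P(Y)$. By naturality, $g\circ f=\partial(P(g)\alpha)$. The map $P(g)$ is composition with the maps $(Ug)^{tC_\ell}$. These are equivariantly null, because $Ug$ is null and $(-)^{tC_\ell}$ is an exact functor on $\Sp^{BS^1}$. Hence $P(g)\alpha=0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:nil}}\label{ssec:proofnil}

\begin{proof}
Consider the maps of cyclotomic spectra
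\[
B\otimes X\otimes I\otimes I\longrightarrow B\otimes X\otimes I\longrightarrow B\otimes X.
\]
Up to reordering the factors, each is the tensor product of $B\otimes\iota$ with an identity map. Since $U$ is symmetric monoidal, Lemma \ref{lem:circle} shows that each becomes null after applying $U$. By Lemma \ref{lem:square} their composite is null in $\CycSp$, so it induces the null map on $\TC(-)/p$. Both $X$ and $X\otimes I\otimes I$ are bounded below. Corollary \ref{cor:assembly} therefore identifies this null map with the one in the statement.
\end{proof}

\section{Passing to Algebraic $K$-theory}\label{sec:K}

We now transport Theorem \ref{thm:nil} from $\TC$ to $K$-theory, and remove the connectivity hypotheses as we do so.

\subsection{Background: Telescopic Purity and the Trace}

\begin{theorem}[\cite{LMMT,CMNN}]\label{thm:lmmt}
Let $n\ge2$. If a map of rings is a $T(n-1)\oplus T(n)$-equivalence, then it induces a $T(n)$-equivalence on $K$-theory. For $p$-local rings the same holds when $n=1$.
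\end{theorem}

\begin{theorem}[Dundas--Goodwillie--McCarthy, Mitchell]\label{thm:trace}
If $A$ is a connective ring and $n\ge2$, then the cyclotomic trace $\K(A)\to\TC(A)$ is a $T(n)$-equivalence.
\end{theorem}

\begin{proof}
This combination is recorded in \cite{LMMT}. By \cite{DGM}, the fiber of the trace for $A$ agrees mod $p$ with the fiber of the trace for $\pi_0A$. The latter is a module over $\K(\bZ)$, which is $T(n)$-acyclic for $n\ge2$ by \cite{Mit}.
\end{proof}

\subsection{The descent tower}

\begin{construction}\label{con:tower}
Fix a ring $B$. For $k\ge0$, the tensor product of $k$ copies of the unit $\bS\to B$ is a cube of rings $J\mapsto B^{\otimes J}$, indexed by the subsets $J\subseteq\{1,\dots,k\}$. For a small stable category $\cC$, let $D_k(\cC)$ be the total fiber of the cube
\[
J\longmapsto\K(\cC\otimes B^{\otimes J}).
\]
Restricting to the face $\{1,\dots,k\}\subseteq\{1,\dots,k+1\}$ gives a tower, natural in $\cC$,
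\[
\cdots\to D_2(\cC)\to D_1(\cC)\to D_0(\cC)=\K(\cC).
\]
For a ring $A$ we put $D_k(A)=D_k(\Perf(A))$. The vertices of the corresponding cube are the spectra $\K(A\otimes B^{\otimes J})$.
\end{construction}

\begin{proposition}\label{prop:Knil}
Let $n\ge2$, let $B$ be an $\bE_\infty$-ring, and let $A$ be a ring. For every $k\ge0$, the map $D_{k+2}(A)\to D_k(A)$ becomes null after tensoring with $B\otimes T(n)/p$.
\end{proposition}

\begin{proof}
Let $a=\tau_{\ge0}A$ and $b=\tau_{\ge0}B$. These are respectively a ring and an $\bE_\infty$-ring. The maps $a\to A$ and $b\to B$ have bounded above cofibers, so they are $T(i)$-equivalences for all $i\ge1$. The same is then true of $a\otimes b^{\otimes J}\to A\otimes B^{\otimes J}$. Consider the maps of cubes
\[
\TC(a\otimes b^{\otimes J})\longleftarrow\K(a\otimes b^{\otimes J})\longrightarrow\K(A\otimes B^{\otimes J}).
\]
At every vertex, the left map is a $T(n)$-equivalence by Theorem \ref{thm:trace} and the right map is one by Theorem \ref{thm:lmmt}. These maps are compatible as $k$ varies.

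Let $I=\fib(\bS\to\THH(b))$. Since $\THH$ is symmetric monoidal, the cube $J\mapsto\THH(a\otimes b^{\otimes J})$ is the tensor product of $\THH(a)$ with $k$ copies of the arrow $\bS\to\THH(b)$. Its total fiber is $\THH(a)\otimes I^{\otimes k}$, and the transition maps are induced by $I\to\bS$. As $\TC$ is exact, we obtain an equivalence of towers
\[
T(n)\otimes D_k(A)\simeq T(n)\otimes\TC\big(\THH(a)\otimes I^{\otimes k}\big).
\]
Apply Theorem \ref{thm:nil} to the $\bE_\infty$-ring $b$ and to $X=\THH(a)\otimes I^{\otimes k}$. It shows that the two-step transition maps on the right become null after tensoring with $b/p$. To conclude, note that $b\otimes T(n)\simeq B\otimes T(n)$.
\end{proof}

\section{The Purity Theorem}\label{sec:purity}

\subsection{Proof of Theorem \ref{thm:purity}}

\begin{proof}
Form the towers of Construction \ref{con:tower} with respect to $B$, and set
\[
\Phi_k=\fib\big(D_k(A)\to D_k(A')\big).
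\]
We must show that $\Phi_0=\fib(\K(f))$ is $B\otimes T(n)$-acyclic. Let $h_*$ be the homology theory represented by $B\otimes T(n)/p$. It is enough to show that $h_*\Phi_0=0$. We will see that the map $h_*\Phi_4\to h_*\Phi_0$ is both an isomorphism and zero.

If $J$ is nonempty, then $A\otimes B^{\otimes J}\to A'\otimes B^{\otimes J}$ is a $T(n-1)\oplus T(n)$-equivalence, by the hypothesis on $f$. By Theorem \ref{thm:lmmt} it induces a $T(n)$-equivalence on $K$-theory. So $\Phi_k$ is the total fiber of a cube whose initial vertex is $\Phi_0$ and whose other vertices are $T(n)$-acyclic. It follows that $\Phi_k\to\Phi_0$ is a $T(n)$-equivalence for every $k$, and in particular an $h_*$-isomorphism.

Next, consider the exact sequences
\[
h_{*+1}D_k(A')\xrightarrow{\ \partial\ }h_*\Phi_k\longrightarrow h_*D_k(A),
\]
which are compatible with the transition maps. Let $x\in h_*\Phi_4$ have image $y\in h_*\Phi_2$. By Proposition \ref{prop:Knil} for $A$, the class $y$ maps to zero in $h_*D_2(A)$. Thus $y=\partial z$ for some $z\in h_{*+1}D_2(A')$. By Proposition \ref{prop:Knil} for $A'$, the class $z$ maps to zero in $h_{*+1}D_0(A')$. Hence $x$ maps to zero in $h_*\Phi_0$.
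\end{proof}

\subsection{Morava $K$-theories}

\begin{corollary}\label{cor:morava}
Let $n\ge2$. If a map of rings is a $K(n-1)\oplus K(n)$-equivalence, then it induces a $K(n)$-equivalence on $K$-theory. For $p$-local rings the same holds when $n=1$.
\end{corollary}

\begin{proof}
For $i\ge1$, the spectra $\BP\otimes T(i)$ and $K(i)$ have the same acyclics \cite[\S1]{Hov}. Since $\MU_{(p)}$ is a sum of suspensions of $\BP$, so do $\MU\otimes T(i)$ and $K(i)$. For $n\ge2$ the claim is therefore Theorem \ref{thm:purity} with $B=\MU$. For $n=1$ it is Theorem \ref{thm:lmmt}, because $T(1)$ and $K(1)$ have the same acyclics by the theorems of Mahowald and Miller.
\end{proof}

Applied to $A\to L_{K(n-1)\oplus K(n)}A$, this proves the theorem stated at the start of the paper.

\begin{corollary}\label{cor:towers}
Let $A$ be a ring and let $n\ge1$.
\begin{enumerate}[{\rm (i)}]
\item $\K(L_n^fA)\to\K(L_nA)$ is a $K(m)$-equivalence for all $m\ge1$.
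\item $\K(L_{T(n)}A)\to\K(L_{K(n)}A)$ is a $K(n+1)$-equivalence.
\item $\K(A_{(p)})\to\K(L_nA)$ is a $K(m)$-equivalence for $1\le m\le n$.
\end{enumerate}
\end{corollary}

\begin{proof}
The maps $A_{(p)}\to L_n^fA\to L_nA$ are $K(i)$-equivalences for $i\le n$. For $i>n$, every $L_n^f$-local spectrum is $K(i)$-acyclic, and this includes $L_n^fA$, $L_nA$, $L_{T(n)}A$ and $L_{K(n)}A$. Finally, $L_{T(n)}A\to L_{K(n)}A$ is a $K(n)$-equivalence. In each case Corollary \ref{cor:morava} applies.
\end{proof}

\section{The Descent Theorem}\label{sec:descent}

In this section $n\ge2$, and $B$ is an $\bE_\infty$-ring with $K(n)_*B\ne0$.

\begin{lemma}\label{lem:Kn-zero}
For every small stable category $\cC$ and every $k\ge0$, the map
\[
K(n)_*D_{k+2}(\cC)\longrightarrow K(n)_*D_k(\cC)
\]
is zero.
\end{lemma}

\begin{proof}
Suppose first that $\cC=\Perf(A)$. By the K\"unneth isomorphism, $K(n)\otimes B\otimes T(n)/p$ is a nonzero sum of suspensions of $K(n)$. So the claim follows from Proposition \ref{prop:Knil}.

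In general, $\cC$ is the filtered union of its thick subcategories generated by a single object, and each of these has the form $\Perf(A)$. The functors $D_k$ preserve filtered colimits, because $K$-theory and the tensor product of categories do. A filtered colimit of zero maps of abelian groups is zero.
\end{proof}

To pass from homology to a limit of localizations, we use the following standard consequence of the Hopkins--Ravenel theorem.

\begin{lemma}\label{lem:limit}
Let $\{Y_k\}$ be a tower of spectra in which each map $Y_{k+2}\to Y_k$ is zero on $K(n)$-homology. Then $\lim_kL_{K(n)}Y_k=0$.
\end{lemma}

\begin{proof}
Let $\mathcal{J}$ be the class of spectra $Z$ for which there is an $N$ such that $Z\otimes Y_{k+N}\to Z\otimes Y_k$ is null for all $k$. This class is closed under shifts, retracts and tensor products with arbitrary spectra. It is also closed under extensions. Indeed, let $Z'\to Z\to Z''$ be a cofiber sequence in which $Z'$ and $Z''$ have constants $N'$ and $N''$. Then $Z\otimes Y_{k+N'+N''}\to Z\otimes Y_{k+N'}$ lifts to $Z'\otimes Y_{k+N'}$, so its composite to $Z\otimes Y_k$ is null.

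Thus $\mathcal{J}$ is a thick tensor ideal. It contains $K(n)$, because $K(n)$-modules are free, so that a map between them which vanishes on homotopy is null.

Let $F$ be a generalized Moore spectrum of type $n$, and let $E_n$ be Morava $E$-theory. The spectrum $E_n\otimes F$ is built by finitely many extensions from suspensions of $K(n)$. By Hopkins and Ravenel, $L_n\bS$ lies in the thick tensor ideal generated by $E_n$ \cite[Chapter 8]{Rav}. Therefore $L_nF=L_n\bS\otimes F$ belongs to $\mathcal{J}$. Since $F$ has type $n$, there is a natural equivalence $L_nF\otimes Y\simeq F\otimes L_{K(n)}Y$. Consequently
\[
F\otimes\lim_kL_{K(n)}Y_k\simeq\lim_k\big(L_nF\otimes Y_k\big)=0.
\]
As $K(n)_*F\neq0$, the spectrum $\lim_kL_{K(n)}Y_k$ is $K(n)$-acyclic. It is also $K(n)$-local, so it vanishes.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:descent}]
Partial totalizations are limits of punctured cubes \cite[Lemma 1.2.4.17]{HA}. This gives fiber sequences, compatible as $k$ varies,
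\[
D_k(\cC)\longrightarrow\K(\cC)\longrightarrow\Tot^{k-1}\K(\cC\otimes B^{\otimes\bullet+1}).
\]
The functor $L_{K(n)}$ commutes with the finite limit $\Tot^{k-1}$. So the fiber of the map in the theorem is $\lim_kL_{K(n)}D_k(\cC)$, which is zero by Lemmas \ref{lem:Kn-zero} and \ref{lem:limit}.

The descent spectral sequence is that of the exact couple
\[
\cdots\to\mathsf{D}^{s+1}\xrightarrow{\ i\ }\mathsf{D}^s\xrightarrow{\ j\ }E_1^s\xrightarrow{\ \partial\ }\mathsf{D}^{s+1}\to\cdots,
\qquad \mathsf{D}^s=K(n)_*D_s(\cC),
\]
where we suppress the internal degree. By Lemma \ref{lem:Kn-zero}, $i^2=0$. The cycles on the third page are therefore
\[
\partial^{-1}(i^2\mathsf{D}^{s+3})=\ker\partial=j(\mathsf{D}^s).
\]
The boundaries on the third page are $j(\ker(\mathsf{D}^s\to\mathsf{D}^{\max(s-2,0)}))$. For $s\ge2$ this is all of $j(\mathsf{D}^s)$, so $E_3^s=0$. For $s=0,1$ the same formulas give $E_3^0\cong\mathsf{D}^0/i\mathsf{D}^1$ and $E_3^1\cong i\mathsf{D}^1$. Hence the spectral sequence converges to $\mathsf{D}^0=K(n)_*\K(\cC)$.
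\end{proof}

\section{Waldhausen's Tower}\label{sec:waldhausen}

Write $\widehat L_n$ for localization at $K(1)\oplus\cdots\oplus K(n)$, so that $\widehat L_nX=(L_nX)^\wedge_p$. The argument of this section follows \cite{BMY}, with Corollary \ref{cor:towers} in place of telescopic purity. The chromatic completion of $\K(\bS)$ is determined there. We include a proof of the weaker statement that we need.

\begin{lemma}\label{lem:complete}
The map $\K(\bS_{(p)})^\wedge_p\to\lim_n\widehat L_n\K(\bS_{(p)})$ has bounded above fiber.
\end{lemma}

\begin{proof}
The fiber is $p$-complete, so it suffices to check this mod $p$. Let $\mathcal{T}$ be the class of spectra $X$ for which $X/p\to\lim_nL_n(X/p)$ has bounded above fiber. This is a thick subcategory, and membership depends only on $X/p$. By \cite{DGM}, $\K(\bS_{(p)})$ agrees mod $p$ with the pullback
\[
\K(\bZ_{(p)})\times_{\TC(\bZ_{(p)})}\TC(\bS_{(p)}).
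\]
We check that the three terms lie in $\mathcal{T}$.

By B\"okstedt, Hsiang and Madsen \cite{BHM}, we have $\TC(\bS_{(p)})/p\simeq(\bS\oplus\Sigma\mathbb{CP}^\infty_{-1})/p$. This spectrum is bounded below, and its $\BP$-homology has projective dimension one over $\BP_*$. Barthel \cite{Bar} proves that a bounded below $p$-local spectrum whose $\BP$-homology has finite projective dimension is the limit of its chromatic tower. So $\TC(\bS_{(p)})\in\mathcal{T}$.

Now let $X$ be $\K(\bZ_{(p)})$ or $\TC(\bZ_{(p)})$. By \cite{Mit}, $X$ is $K(i)$-acyclic for $i\ge2$. Hence $L_n(X/p)=L_1(X/p)=L_1^f(X/p)$ for all $n\ge1$. The map $X/p\to L_1^f(X/p)$ has bounded above fiber by the Lichtenbaum--Quillen theorem for $\bZ_{(p)}$ and its analog for $\TC$; both are the case of height zero in \cite[\S3.4]{HW}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:split}]
By Corollary \ref{cor:towers}(iii), the map of towers
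\[
\{\widehat L_n\K(\bS_{(p)})\}_n\longrightarrow\{\widehat L_n\K(L_n\bS)\}_n
\]
is an equivalence. The map of Lemma \ref{lem:complete} therefore factors as
\[
\K(\bS_{(p)})^\wedge_p\longrightarrow\lim_n\K(L_n\bS)^\wedge_p\longrightarrow\lim_n\widehat L_n\K(L_n\bS)\simeq\lim_n\widehat L_n\K(\bS_{(p)}).
\]
By that lemma, the composite is an equivalence after applying $\tau_{\ge d}$ for $d$ large. For such $d$, the first map acquires a retraction.
\end{proof}

\appendix

\section{Counterexamples}\label{sec:examples}

Here we justify the remarks on the hypotheses made in the introduction. Fix $n\ge2$. For a spectrum $M$, let $\bS\{M\}=\bigoplus_{k\ge0}M^{\otimes k}$ be the free ring on $M$.

\begin{lemma}\label{lem:free}
If $M$ is $1$-connective, then $L_{T(n)}\Sigma M$ is a retract of the $T(n)$-localization of the cofiber of $\K(\bS)\to\K(\bS\{M\})$.
\end{lemma}

\begin{proof}
For an augmented ring $A$ there is a natural map
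\[
\rho\colon\K(A)\to\THH(A)\to\THH(A;\bS)=\bS\otimes_A\bS.
\]
When $A=\bS\{M\}$, its target is $\bS\oplus\Sigma M$, naturally in $M$.

Suppose first that $M=\Sigma^\infty Y$ for a connected pointed space $Y$. Then $\bS\{M\}=\Sigma^\infty_+\Omega\Sigma Y$, its Hochschild homology is the suspension spectrum of the free loop space of $\Sigma Y$, and the map to $\bS\otimes_A\bS=\Sigma^\infty_+\Sigma Y$ evaluates a loop at the basepoint of the circle. The trace carries the assembly map $\Sigma^\infty_+\Sigma Y\to\K(A)$ to the inclusion of the constant loops \cite{BHM}. So in this case $\rho$ has a section.

In general, take $Y=\Omega^\infty M$. The counit $\Sigma^\infty Y\to M$ has a section after applying $\Omega^\infty$. Since $L_{T(n)}$ factors through $\Omega^\infty$ by way of the Bousfield--Kuhn functor \cite{Kuh}, the counit has a $T(n)$-local section. By naturality, $\rho$ has a $T(n)$-local section for $\bS\{M\}$ as well. Finally, naturality for the map $0\to M$ shows that the component of $\rho$ landing in $\Sigma M$ is null on $\K(\bS)$, so it factors through the cofiber.
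\end{proof}

\begin{example}\label{ex:heights}
Both heights are needed in Corollary \ref{cor:morava}. The map $\BP\langle n-1\rangle\to0$ is a $K(n)$-equivalence, yet $L_{K(n)}\K(\BP\langle n-1\rangle)\neq0$ for the forms constructed in \cite{HW}, by \cite[Corollary 5.0.2]{HW}. In the other direction, let $M$ be a $1$-connective finite spectrum of type $n$. Then $\bS\to\bS\{M\}$ is a $K(n-1)$-equivalence, and by Lemma \ref{lem:free} it does not induce a $K(n)$-equivalence on $K$-theory.
\end{example}

\begin{example}\label{ex:telescopic}
By \cite{BHLS} there is a spectrum $N$ which is $K(n)$-acyclic but not $T(n)$-acyclic. Let $F$ be finite of type $n$, and put $M=\tau_{\ge1}(F\otimes N)$. Then $M$ is $K(n-1)\oplus K(n)$-acyclic, so $\bS\to\bS\{M\}$ is a $K(n-1)\oplus K(n)$-equivalence. By Corollary \ref{cor:morava} it induces a $K(n)$-equivalence on $K$-theory. Since $L_{T(n)}M\ne0$, Lemma \ref{lem:free} shows that it does not induce a $T(n)$-equivalence.
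\end{example}

\begin{example}\label{ex:Em}
For each $m$, Burklund constructs an $\bE_m$-ring $B$ whose underlying spectrum is finite of type $n$ \cite{Bur}. In particular $K(n)_*B\ne0$. Take $A=\BP\langle n-1\rangle$. For nonempty $J$, the ring $A\otimes B^{\otimes J}$ is $T(n-1)$-acyclic because $B$ is, and $T(n)$-acyclic because $A$ is. Its $K$-theory is then $K(n)$-acyclic by Theorem \ref{thm:lmmt}. So every term of the descent diagram vanishes, although $L_{K(n)}\K(A)\neq0$.
\end{example}

\end{document}
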